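\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{algo}[thm]{Algorithm}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\CC{\mathcal C}
\newcommand\DD{\mathcal D}
\newcommand\FF{\mathcal F}
\newcommand\wt{\widetilde}
\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\tr{tr}

\begin{document}
\title[The complexity of Thurston equivalence]{The complexity of Thurston equivalence.\\ Topological polynomials and torus maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Bartholdi and Dudko proved that Thurston equivalence is decidable, and conjectured that the conjugacy and centralizer problems in every mapping class biset are solvable in polynomial time.

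We prove the conjecture for all topological polynomials, obstructed or not. We disprove it in general: among the twists of a Latt\`es map of degree $4$ with five marked points, conjugators may need exponential length. Merely deciding conjugacy among these twists is as hard as quadratic residuosity modulo a product of two safe primes.
\end{abstract}
\maketitle

\section{Introduction}
Let $A\subset S^2$ be finite. A \emph{Thurston map} is an orientation-preserving branched self-covering $f$ of $(S^2,A)$ whose critical values lie in $A$. It is a \emph{topological polynomial} if it has degree at least $2$ and $f^{-1}(\infty)=\{\infty\}$ for some point $\infty\in A$.

Bartholdi and Dudko~\cite{BD2} proved that combinatorial equivalence of Thurston maps is decidable, and that centralizers are computable. Their algorithm comes with no bound on its running time. They conjectured~\cite[Conjecture~E]{BD2} that, for every $f$, both problems can be solved in polynomial time in the \emph{mapping class biset} $M(f)$, the set of twists of $f$. We settle this conjecture. It holds for polynomials:

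\begin{mainthm}[= Theorem~\ref{thm:poly}]\label{thm:A}
Let $f$ be a topological polynomial or a homeomorphism. Then the conjugacy and centralizer problems in $M(f)$ are solvable in polynomial time.

In particular, Thurston equivalence of topological polynomials with bounded degree and boundedly many marked points is decidable in polynomial time.
\end{mainthm}

It fails in general. Recall that a prime $p$ is \emph{safe} if $(p-1)/2$ is prime.

\begin{mainthm}[See Theorems~\ref{thm:long} and~\ref{thm:QR}]\label{thm:B}
Let $f$ be the Latt\`es map induced by $z\mapsto2z$ on $\R^2/\Z^2$, marked at its four post-critical points and at one further fixed point.
\begin{enumerate}
\item There is $c>0$ such that, for all large $n$, there are conjugate elements of length at most $n$ in $M(f)$ all of whose conjugators have length at least $2^{cn}$.
\item If one can decide in polynomial time whether two elements of $M(f)$ are conjugate, without producing a conjugator, then quadratic residuosity modulo a product of two safe primes is decidable in expected polynomial time.
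\end{enumerate}
\end{mainthm}

The first part refutes the conjecture unconditionally. The second shows that, under a standard cryptographic assumption, no change in the format of the output can rescue it.

Decidability was obtained for unobstructed maps by Bonnot--Braverman--Yampolsky~\cite{BBY} and for many obstructed maps by Selinger--Yampolsky~\cite{SY}. Rafi--Selinger--Yampolsky~\cite{RSY} gave a second proof in general. Fast algorithms were known when $M(f)$ is contracting, as in the twisted rabbit problem solved by Bartholdi--Nekrashevych~\cite{BN}. Nekrashevych~\cite{Nek} showed that this is the case for hyperbolic polynomials, but it is never the case if $M(f)$ contains an obstructed map. An efficient symbolic spider algorithm is announced in~\cite{BD3}; to our knowledge it has not appeared.

The closest work to Theorem~\ref{thm:A} is that of Belk--Lanier--Margalit--Winarski~\cite{BLMW}. They recognize every topological polynomial by repeatedly lifting a tree, and leave the rate of convergence open. We use their iteration and prove that polynomially many steps suffice.

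For homeomorphisms, the Nielsen--Thurston type is computable in polynomial time by Calvez~\cite{Cal} and Bell--Webb~\cite{BW}. Polynomial-time solutions of the conjugacy problem were announced by Bell--Webb and by Margalit--Strenner--Yurtta\c s, see~\cite{SW,BD3}. Since we know of no published proof, we give one for spheres in~\S\ref{s:homeo}.

\subsection{The decision problems}
Let $\Mod(S^2,A)$ be the pure mapping class group, with a fixed finite generating set. The biset $M(f)$ consists of the isotopy classes of the maps $m'fm''$ with $m',m''\in\Mod(S^2,A)$. An element is given by words for $m'$ and $m''$, and its \emph{length} is their total length. Following~\cite[\S1.1 and \S5]{BD2}, we consider:
\begin{description}
\item[The conjugacy problem] Given $g,g'\in M(f)$, decide whether $hg=g'h$ for some $h\in\Mod(S^2,A)$, and if so return a word for $h$.
\item[The centralizer problem] Given $g\in M(f)$, return words generating a group $K$, and the values on them of a homomorphism $K\to\Z^r$ with kernel $Z(g)=\{h\mid hg=gh\}$.
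\end{description}
Combinatorial equivalence is conjugacy after one of finitely many relabellings of $A$, and there are finitely many bisets with given degree and given $\#A$. The second statement of Theorem~\ref{thm:A} therefore follows from the first.

\subsection{Algorithms}
The main new step is a combinatorial dichotomy, Lemma~\ref{lem:halving}. When two arcs or curves are lifted many times, either they lose a definite proportion of their intersections, or a disk cut out by them lifts homeomorphically throughout. The second case can be repeated only with disks containing more marked points. This leads in polynomial time either to a Levy cycle or to one of finitely many maps.

We then cut along a canonical multicurve, solve the problems for the small maps, and reassemble the solutions. This last step is the method of~\cite[Theorem~B]{BD2}; we add only the estimate of its cost.

Theorem~\ref{thm:B} rests on the fact that a torus map of length $n$ can have exponentially many fixed points, which its centralizer permutes by modular multiplication. We do not know whether the conjecture holds for all maps that have no small map doubly covered by a torus endomorphism.

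\subsection{Notation}
Maps are composed from right to left, unlike in~\cite{BD2}. The map $f$ is fixed: constants, finite tables and the degrees of polynomial bounds may depend on it. Curves are simple and closed, and $i(\cdot,\cdot)$ is the geometric intersection number. A multicurve $\CC$ is \emph{invariant} if $g^{-1}(\CC)=\CC$ up to isotopy, after discarding inessential and duplicate curves. We choose one \emph{standard} multicurve in each of the finitely many $\Mod(S^2,A)$-orbits.

\section{Computing in mapping class bisets}\label{s:bisets}
\subsection{Lifting}
Let $M$ be the mapping class biset of a sphere map $(S^2,A')\to(S^2,A)$. The action of $\Mod(S^2,A')$ by precomposition is free and has finitely many orbits~\cite[\S6.2]{BD2}. Fix a set $X$ of representatives, so that every element is uniquely of the form $xm$ with $x\in X$.

A finite table rewrites $sx$ in this form for each generator $s$. We may therefore put elements of $M$ in this form, and multiply them by mapping classes, in linear time. The word problem in mapping class groups is solvable in quadratic time~\cite{Mos}, so we may test equality in $M$. We may also test whether $m(\gamma)=\gamma'$ for fixed curves $\gamma,\gamma'$, by testing whether $m$ conjugates the corresponding Dehn twists.

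A coset $cK$ is always given by a word for $c$ and a list of words generating $K$.

\begin{lem}\label{lem:coset}
Let $Q$ be a product of mapping class groups, acting on $M$ through a factor $\Mod(S^2,A)$. Given $g,g'\in M$ and a coset $cK\subseteq Q$, the set
\[\{(h,h^\sharp)\in cK\times\Mod(S^2,A')\mid hg=g'h^\sharp\}\]
is empty or a coset, and is computable in polynomial time.
\end{lem}
\begin{proof}
The group $Q$ acts on the finite set $M/\Mod(S^2,A')$. By enumerating the $K$-orbit of the class of $g$, we find Schreier generators for its stabilizer $K'$. We also find $c'\in cK$ taking the class of $g$ to that of $g'$, if there is one. The size of the data grows by a bounded factor. By freeness, the equation $kg=gk^\flat$ defines a homomorphism $k\mapsto k^\flat$ on $K'$. The required set is $\{(c'k,c'^\sharp k^\flat)\mid k\in K'\}$.
\end{proof}

\subsection{Decompositions}\label{ss:decomp}
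Let $\CC$ be a standard multicurve, with stabilizer $G\le\Mod(S^2,A)$ and small spheres $(S_v)_{v\in V}$. There is a central extension
\[1\longrightarrow\Z^\CC\longrightarrow G\longrightarrow\prod_v\Mod(S_v)\longrightarrow1,\]
whose kernel consists of the multitwists along $\CC$. If $\CC$ is $g$-invariant, then $g$ induces a map $v\mapsto g(v)$ on $V$ and \emph{small maps} $g_v\colon S_v\to S_{g(v)}$. Their compositions along cycles are the \emph{return maps}, see~\cite[\S4]{BD2}.

These data are computable in polynomial time. The projection $h\mapsto h_v$ erases all marked points but one in each disk complementary to $S_v$, so it is computed letter by letter. Words in $\Mod(S_v)$ are lifted to $G$ letter by letter. Each $\gamma\in\CC$ separates into two pairs some four marked points that no other curve of $\CC$ separates in this way. Erasing all other points gives the $\gamma$-exponent of a multitwist, which is thus at most linear in its length.

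Finally, the elements of $M(f)$ leaving $\CC$ invariant form finitely many orbits under precomposition by $G$. Writing $g=xm$ with $x$ in a finite set and $m\in G$, we get $g_v=x_vm_v$. The small maps and the return maps therefore lie in finitely many bisets, and have length linear in that of $g$.

\begin{algo}\label{algo:assemble}
\textsc{Given} $g,g'\in M(f)$ leaving $\CC$ invariant and inducing the same map on $V$, and given, for one vertex $v$ in each cycle, the coset of conjugators between their return maps on $S_v$,\\
\textsc{Decide} whether $g,g'$ are conjugate under $G$, \textsc{find} a conjugator, and \textsc{compute} $Z(g)\cap G$ \textsc{as follows:}
\begin{enumerate}
\item Start with the product of the given cosets. Order the remaining vertices so that $g(v)$ precedes $v$. For each of them, use Lemma~\ref{lem:coset} to adjoin a coordinate $h_v$ satisfying $h_{g(v)}g_v=g'_vh_v$.
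\item For each initial vertex $v$, use Lemma~\ref{lem:coset} to impose $h_{g(v)}g_v\in g'_v\Mod(S_v)$.
\item Take the preimage of the resulting coset in $G$. Use Lemma~\ref{lem:coset} to pass to the coset $cK$ of those $h$ with $hg=g'h^\sharp$ for some $h^\sharp$. If any coset so far is empty, return \texttt{fail}.
\item Compute $t=c^{-1}c^\sharp\in\Z^\CC$ and the homomorphism $\chi\colon K\to\Z^\CC$ given by $\chi(k)=k^{-1}k^\flat$. Return $ck$ if some $k\in K$ has $\chi(k)=-t$, and \texttt{fail} otherwise.
\item Run the same steps with $g'=g$, and return $Z(g)\cap G$ as $\ker\chi$.
\end{enumerate}
The running time is polynomial.
\end{algo}
\begin{proof}[Correctness of the algorithm]
In Step~(2) we have $h_{g(v)}g_v=g'_vh'$ for some $h'$. Composing around the cycle gives $h_vR=R'h'$ for the return maps $R,R'$. Since $h_vR=R'h_v$, freeness gives $h'=h_v$. After Step~(2) we thus have all solutions of the system $h_{g(v)}g_v=g'_vh_v$, $v\in V$.

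In Step~(3), the class $h^\sharp$ preserves $\CC$, and $g'_vh^\sharp_v=h_{g(v)}g_v=g'_vh_v$. By freeness again, $h^{-1}h^\sharp\in\Z^\CC$. Similarly $\chi(k)\in\Z^\CC$. As $\Z^\CC$ is central, $\chi$ is a homomorphism, and $h^{-1}h^\sharp=t+\chi(k)$ for $h=ck$. The conjugators are exactly the $h$ with $h^\sharp=h$.

Lemma~\ref{lem:coset} is used boundedly many times. In Step~(4), the vector $t$ and the images of the generators have norm at most a polynomial $P$. If $-t$ is a sum of these images and their negatives, then by the Steinitz lemma the terms may be ordered so that all partial sums have norm $O(P)$. A search among the polynomially many such lattice points finds $k$, as a word of polynomial length.
\end{proof}

\section{Topological polynomials}\label{s:poly}
In this section $f$ is a topological polynomial, $g\in M(f)$, and $a=\#A\ge4$; for smaller $a$ the mapping class group is trivial. We work in the plane $S^2\setminus\{\infty\}$. A \emph{disk} is a closed Jordan disk in the plane whose boundary avoids $A$. Components of preimages of disks are disks. By the argument principle, an iterate of $g$ that is injective on the boundary of a disk is injective on the disk.

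The map $g$ is \emph{Levy-free} if no essential curve is isotopic to an iterated preimage of itself that maps by degree $1$. A \emph{Levy system} is a non-empty collection $\DD$ of disjoint disks whose boundaries form an invariant multicurve, and whose periodic disks map by degree $1$.

\subsection{Line systems}
A \emph{line} is a properly embedded line in the plane that avoids $A$ and has marked points on both sides. A \emph{line system} is an isotopy class of collections of disjoint, non-isotopic lines separating all finite marked points from one another. It has fewer than $2a$ lines. Line systems are dual to the trees of~\cite{BLMW}.

Every component of the preimage of a line maps homeomorphically to it. A simply connected region with at most one marked point pulls back to regions of the same kind. After discarding inessential and duplicate components, the preimage of a line system $\alpha$ is therefore a line system $\lambda_g\alpha$.

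Let $F$ be an iterate of $g$, let $x,y$ be lines or curves, and let $\wt x$ be a component of $F^{-1}(x)$ mapping homeomorphically to $x$. Lifting a minimal position gives
\begin{equation}\label{eq:monotone}
\sum_{\wt y\text{ component of }F^{-1}(y)}i(\wt x,\wt y)\le i(x,y).
\end{equation}

\subsection{Chains of disks}
For $r\ge2$, an \emph{$r$-chain of length $w$} is a sequence of disks $D_0,\dots,D_w$, each containing at least $r$ marked points, such that $D_{j+1}$ is isotopic to a component of $g^{-1}(D_j)$ that maps homeomorphically. A disk containing all finite marked points has connected preimage, of degree at least $2$. Hence $\partial D_j$ is essential for $j<w$, and there is no $(a-1)$-chain of positive length.

\begin{lem}\label{lem:halving}
Let $w\ge1$ and $F=g^w$.
\begin{enumerate}
\item Let $x,y$ be lines, with $F$-lifts $\wt x,\wt y$, and set $I=i(x,y)$. Either $i(\wt x,\wt y)\le I-\lfloor I/3\rfloor$, or there is a $2$-chain $E_0,\dots,E_w$.
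\item Let $D_0,\dots,D_w$ be an $r$-chain, and set $x=\partial D_0$ and $\wt x=\partial D_w$. Let $y$ be a line or a curve, with an $F$-lift $\wt y$ mapping homeomorphically, and set $I=i(x,y)$. Either $i(\wt x,\wt y)\le I/2+1$, and even $i(\wt x,\wt y)\le I/2$ if $y$ is a curve, or there is an $(r+1)$-chain $E_0,\dots,E_w$.
\end{enumerate}
In both cases, $i(\partial E_0,z)\le2i(x,z)+2i(y,z)$ for every line $z$.
\end{lem}
\begin{proof}
Put $x,y$ in minimal position and take their actual lifts. Identify $\wt y$ with $y$ by means of $F$, so that $\wt x\cap\wt y$ becomes a subset of $x\cap y$. We use that $i(\wt x,\wt y)$ may be computed with homotopies of $\wt y$ rather than isotopies.

(1) Choose $\lfloor I/3\rfloor$ disjoint blocks of three points of $x\cap y$ that are consecutive along $y$. Suppose that all three points of a block lie on $\wt x$. The two arcs of $\wt y$ between them lie on opposite sides of $\wt x$, and each cuts off a bounded region. If one of these regions contains no marked point, push its arc across $\wt x$. Different blocks involve disjoint arcs, so these moves can be made simultaneously. Every block thus loses a crossing, unless for some block both regions contain marked points.

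In that case, let $\Theta$ be the union of the two arcs and of the segment of $\wt x$ spanned by the three points. The map $F$ is injective on $\Theta$, because it is injective on $\wt x$ and on $\wt y$, and the interiors of the arcs map outside $x$. It is also locally injective near $\Theta$, so it is injective on a regular neighbourhood of $\Theta$. The outer boundary of this neighbourhood bounds a disk $E_w$ with at least two marked points, on which $F$ is injective. Set $E_j=g^{w-j}(E_w)$. Marked points map to marked points, so this is a $2$-chain.

(2) Consider the arcs of $y$ outside $D_0$ with both endpoints on $x$. There are $I/2$ of them if $y$ is a curve, and at least $I/2-1$ if $y$ is a line. They have no common endpoints. If the lift of such an arc has both endpoints on $\wt x$, then together with $D_w$ it encloses a bounded region. If this region has no marked point, push the arc into $D_w$. Every arc thus loses a crossing, unless one of the regions contains a marked point.

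In that case, let $E_w$ be the union of this region and $D_w$. It has at least $r+1$ marked points, and $F$ is injective on its boundary. We conclude as before.

In both cases $\partial E_0$ runs at most twice along any part of $x\cup y$. This gives the last claim.
\end{proof}

\subsection{Convergence of the iteration}
\begin{prop}\label{prop:converge}
Let $\alpha_0,\beta_0$ be line systems, and set $\alpha_k=\lambda_g^k\alpha_0$ and $\beta_k=\lambda_g^k\beta_0$. Let $N\ge1$ be such that $i(x,y)\le2^N$ for all $x\in\alpha_0$ and $y\in\alpha_1\cup\beta_0$. Then, for some $k=O(N^{a-2})$, one of the following holds:
\begin{enumerate}
\item[(i)] $i(x,y)\le2$ for all $x\in\alpha_k$ and $y\in\beta_k$;
\item[(ii)] $g$ has a Levy system $\DD$ with $i(x,\partial D)\le2$ for all $x\in\alpha_k$ and $D\in\DD$.
\end{enumerate}
Moreover, if $g$ is not Levy-free then it has a Levy system.
\end{prop}
\begin{proof}
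For a line or curve $z$, set $\|z\|_k=1+\sum_{x\in\alpha_k}i(z,x)$. Realize everything by hyperbolic geodesics. The system $\alpha_k$ cuts $z$ into at most $\|z\|_k$ segments, each in an ideal polygon with at most one puncture. Two simple segments in such a polygon meet at most twice, so
\begin{equation}\label{eq:product}
i(z,z')\le2\|z\|_k\|z'\|_k.
\end{equation}
By~\eqref{eq:monotone}, lines of $\alpha_k$ meet lines of $\alpha_{k+1}\cup\beta_k$ at most $2^N$ times. Together with~\eqref{eq:product}, this gives the first of the inequalities
\begin{equation}\label{eq:heights}
\|z\|_{k\pm1}\le 2^{O(N)}\|z\|_k,\qquad\|\wt z\|_{k+1}\le\|z\|_k.
\end{equation}
The second holds, by~\eqref{eq:monotone}, whenever $\wt z$ is a $g$-lift of $z$ that maps homeomorphically.

\emph{Claim.} For $2\le r\le a-1$ and each constant $B$, there is $W=O(N^{a-1-r})$ with the following property. If $D_k,\dots,D_{k+W}$ is an $r$-chain with $\|\partial D_k\|_k\le2^{BN}$, then (ii) holds at some index at most $k+W$.

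We use descending induction on $r$. For $r=a-1$ take $W=1$, since there is no such chain. Let $r<a-1$. At time $j\ge k$, consider the pairs $(x,y)$ such that $x$ is one of the curves
\begin{equation}\label{eq:curves}
\partial D_j,\ \partial D_{j+1},\ \dots,\ \partial D_{j+a-3},
\end{equation}
and $y$ is either one of these curves or a line of $\alpha_j$. By~\eqref{eq:heights}, the quantities $\|x\|_j$ and $\|y\|_j$ are at most $2^{O(N)}$, uniformly in $j$. By~\eqref{eq:product}, so is $i(x,y)$. Choose a constant $B'$ with $2\|x\|_j+2\|y\|_j\le2^{B'N}$ for all pairs, and let $w$ be the length given by the Claim for $r+1$ and $B'$.

Every pair at time $j+w$ is a $g^w$-lift of a pair at time $j$. Apply Lemma~\ref{lem:halving}(2) to all of them, at the times $j=k,k+w,k+2w,\dots$. If it ever produces an $(r+1)$-chain, then $\|\partial E_0\|_j\le2^{B'N}$, and we are done by induction. Otherwise, after $O(N)$ rounds, the curves~\eqref{eq:curves} are pairwise disjoint and meet each line of $\alpha_j$ at most twice.

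There are $a-2$ of these curves, so two of them are isotopic. We obtain a cycle $\DD_0$ of disks, with disjoint and non-isotopic boundaries, each a homeomorphic lift of the previous one. They all contain the same number of marked points, so they are not nested, and hence are disjoint.

Let $\DD_s$ consist of the components of $g^{-s}(\bigcup\DD_0)$ that contain at least two marked points. These collections of disjoint disks increase with $s$, up to isotopy, and each determines the next. They stabilize by $s=a$, at a Levy system. By~\eqref{eq:monotone}, its curves meet each line of $\alpha_{j+a}$ at most twice. A length $W=O(Nw)$ suffices for all of this, which proves the Claim.

Now apply Lemma~\ref{lem:halving}(1) to the pairs in $\alpha_j\times\beta_j$, at the times $j=0,w,2w,\dots$. Here $w=O(N^{a-3})$ is given by the Claim for $r=2$ and a suitable $B$. If a $2$-chain appears, we obtain (ii). Otherwise the largest intersection number shrinks by a factor of at most $4/5$ in each round, as long as it is at least $3$. We reach (i) after $O(N)$ rounds.

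Finally, a map that is not Levy-free has an infinite periodic $2$-chain, to which the Claim applies.
\end{proof}

\subsection{The Levy decomposition}
The group $\Mod(S^2,A)$ acts on line systems with finitely many orbits, and we choose one standard system in each. The action is free: a pure class preserving a system fixes each line and each of its sides, so is trivial by the Alexander method~\cite[\S2.3]{FM}. The number of systems whose lines meet those of a given system at most $K$ times is bounded in terms of $K$ and $a$.

Let $\FF$ be the set of $g\in M(f)$ such that, for some standard system $\alpha$, the lines of $\alpha$ and of $\lambda_g\alpha$ meet pairwise at most twice. This set is finite, because $\lambda_{xm}\alpha=m^{-1}\lambda_x\alpha$ determines $m$ once $x$ is known. We tabulate a Levy system for each element of $\FF$ that has one, and the conjugacies among the others.

\begin{algo}\label{algo:levy}
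\textsc{Given} $g\in M(f)$ of length $n$,\\
\textsc{Compute} $h\in\Mod(S^2,A)$ such that $hgh^{-1}$ either is a Levy-free element of $\FF$ or has a standard Levy system, \textsc{as follows:}
\begin{enumerate}
\item Let $\alpha_0$ be standard. For $k=0,1,2,\dots$, compute a word $h_k$ such that $h_k\alpha_k$ is standard, and set $g_k=h_kgh_k^{-1}$.
\item If $g_k\in\FF$, finish using the table.
\item Test the finitely many collections of disks whose boundaries meet each line of $h_k\alpha_k$ at most twice. If one is a Levy system for $g_k$, make it standard and stop.
\end{enumerate}
The running time is polynomial.
\end{algo}
\begin{proof}[Correctness of the algorithm]
Join two line systems by an edge if their lines meet pairwise at most $K$ times. This graph is locally finite, and is connected for a large constant $K$ because $\Mod(S^2,A)$ is finitely generated. By~\eqref{eq:monotone}, $\lambda_g$ maps edges to edges or vertices; compare~\cite{BLMW}. A path of length $O(n)$ from $\alpha_0$ to $\alpha_1$ is read off from the word for $g$. Lifting it $k$ times gives a path from $\alpha_k$ to $\alpha_{k+1}$ that is no longer.

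An edge joins $u^{-1}\sigma$ to $(eu)^{-1}\sigma'$, with $\sigma,\sigma'$ standard and the label $e$ in a fixed finite set. Write $ug=xm$. The label of the lifted edge depends only on $(x,\sigma,e,\sigma')$, and so does the value of $x$ at the next vertex. Paths are therefore lifted by table look-up, and $h_k$ is a word of length $O(kn)$.

By~\eqref{eq:product}, intersection numbers grow at most exponentially along a path. We may thus apply Proposition~\ref{prop:converge} with $\beta_0=\alpha_1$ and $N=O(n)$. The algorithm stops at some $k=O(n^{a-2})$, and its tests take polynomial time by~\S\ref{s:bisets}.
\end{proof}

\begin{lem}\label{lem:rigid}
If $g$ is Levy-free, then $Z(g)$ is trivial.
\end{lem}
\begin{proof}
This is a case of Thurston rigidity, but it also follows from the above. Let $h\in Z(g)$, and apply Proposition~\ref{prop:converge} with $\beta_0=h^j\alpha_0$, so that $\beta_k=h^j\alpha_k$. For each $j$ and all large $k$, the lines of $h^j\alpha_k$ meet those of $\alpha_k$ at most twice. The number of such systems is bounded independently of $k$, so $h$ has finite order by freeness. The group $\Mod(S^2,A)$ is torsion-free.
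\end{proof}

Every Thurston map has a unique minimal invariant multicurve whose return maps are all homeomorphisms or Levy-free, see~\cite{BD4} and~\cite[\S7]{BD2}. It is called the \emph{canonical Levy multicurve}.

\begin{cor}\label{cor:canonical}
In polynomial time, one can conjugate $g$ so that its canonical Levy multicurve is standard. This multicurve is empty or bounds a Levy system, and the small map on the sphere containing $\infty$ is Levy-free.
\end{cor}
\begin{proof}
Run Algorithm~\ref{algo:levy}. If it finds a Levy system $\DD$, consider the \emph{outer map}, obtained by collapsing the disks of $\DD$ to points. It is a topological polynomial with fewer marked points. Run the algorithm on it, and lift the conjugator as in~\S\ref{ss:decomp}.

Suppose that the outer map has a Levy system $\DD'$. Replace $\DD$ by the disks of $\DD'$ together with the disks of $\DD$ outside them. This is a Levy system for $g$, because a preimage of a disk of $\DD'$ either belongs to $\DD'$ or contains at most one marked point of the outer sphere. After fewer than $a$ repetitions, the outer map is Levy-free.

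All other return maps are homeomorphisms. Every disk is an iterated preimage of a periodic one, so a proper invariant subcollection must omit a cycle of disks. That cycle then prevents its outer map from being Levy-free. The multicurve is therefore minimal.
\end{proof}

\section{Homeomorphisms}\label{s:homeo}
Let $S$ be a sphere with at least four marked points. In this section $\varphi,\psi$ are mapping classes that need not be pure, while conjugators are taken in $\Mod(S)$.

\begin{prop}\label{prop:homeo}
In polynomial time, one can
\begin{enumerate}
\item find $h\in\Mod(S)$ taking the canonical reduction system of $\varphi$ to a standard multicurve;
\item find the coset of conjugators from $\varphi$ to $\psi$, if these are periodic or pseudo-Anosov.
\end{enumerate}
\end{prop}

\subsection{Hulls}
We use the marking graph of $S$, with base marking $\mu$. For each essential subsurface $Y$, including annuli and $S$ itself, let $\pi_Y$ be the projection to its curve graph and $d_Y$ the distance there. We need the following facts, with uniform constants.

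By Masur--Minsky~\cite{MM1,MM2}, the curve graphs are hyperbolic and the $\pi_Y$ are coarsely Lipschitz. Markings with close projections to every $Y$ are close. Translation lengths of pseudo-Anosov classes are bounded away from $0$. A geodesic all of whose vertices cut $Y$ has bounded image under $\pi_Y$ (\emph{bounded geodesic image}). By Behrstock~\cite{Beh}, if $Y$ and $Z$ overlap, then for every marking $\nu$ one of $d_Y(\nu,\partial Z)$ and $d_Z(\nu,\partial Y)$ is bounded.

Let $F$ be a set of markings of bounded cardinality, and let $K$ be a large constant. The \emph{hull} $H_K(F)$ consists of the markings $\nu$ such that, for every $Y$, the projection $\pi_Y\nu$ is within $K$ of a geodesic joining two points of $\pi_YF$.

There is a coarsely Lipschitz retraction $\rho_F$ onto $H_K(F)$. Up to bounded error, $\pi_Y\rho_F\nu$ is the closest point to $\pi_Y\nu$ on these geodesics~\cite[Proposition~5.2]{BKMM}. Moreover, $H_K(F)$ is uniformly quasi-isometric to a CAT(0) cube complex of bounded dimension that is the convex hull of $\#F$ vertices~\cite[Theorem~2.1]{BHS}.

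\begin{lem}\label{lem:hull}
Given $F$ by words, one can compute in polynomial time a list of markings, given by words, that contains $H_K(F)$.
\end{lem}
\begin{proof}
By Dilworth's theorem, the hyperplanes separating two vertices of the cube complex split into boundedly many nested families. So all its hyperplanes do, and a vertex is determined by its position in each family. The size of $H_K(F)$ is therefore polynomial in the diameter of $F$.

Curve graph geodesics are computable in polynomial time from normal coordinates~\cite[Theorem~1.3]{BW}; for four-holed spheres one uses the Euclidean algorithm. Projections are also computable. Change the triangulation so that it meets $\partial Y$ boundedly often~\cite{Bell}. Then extract an arc in $Y$ by~\cite{AHT}, or read the twist coordinate if $Y$ is an annulus.

Fix $\nu_0\in F$, and let $\nu$ be a marking. We list subsurfaces recursively, starting with $S$. For each non-annular $Z$ in the list, compute a geodesic from $\pi_Z\nu_0$ to $\pi_Z\nu$. For each of its vertices $\gamma$, add the annulus about $\gamma$ and the components of $Z\setminus\gamma$ other than pairs of pants. The depth of the recursion is bounded, so the list has polynomial size. By bounded geodesic image, it contains every $Y$ for which $d_Y(\nu_0,\nu)$ is large.

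Computing the distances between the projections of $F\cup\{\nu\}$ to these $Y$ gives a polynomial-time test. It accepts every point of $H_K(F)$, and only points of $H_{K'}(F)$ for some constant $K'$. The retraction shows that $H_K(F)$ is connected by steps of bounded size. A search from $\nu_0$ through accepted markings therefore visits all of it, in polynomially many steps.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:homeo}}
(1) The canonical reduction system $\CC$ is computable in normal coordinates in polynomial time~\cite[Theorem~1.2]{BW}. For each $\gamma\in\CC$, a bounded power of $\varphi$ is pseudo-Anosov on a piece $Z$ adjacent to $\gamma$, or else twists non-trivially on the annulus $Z$ about $\gamma$. For a large constant $N$, all the distances $d_Z(\mu,\varphi^N\mu)$ are thus large. Set $F=\{\mu,\varphi^N\mu\}$.

If $\gamma$ cuts a subsurface $Y$, then $Y$ overlaps or properly contains $Z$. By Behrstock's inequality or bounded geodesic image, $\pi_Y\gamma$ is then close to a geodesic joining the points of $\pi_YF$. So, for a marking $\nu$ whose base contains $\CC$, the projection $\pi_Y\rho_F\nu$ is close to $\pi_Y\CC$ whenever $\CC$ cuts $Y$.

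It follows that $\rho_F\nu$ is close to a marking whose base contains $\CC$, namely one obtained by completing $\CC$ with the projections of $\rho_F\nu$ to the complementary pieces and annuli. We find such a marking near the list of Lemma~\ref{lem:hull}, and its word gives $h$.

(2) Periodicity is tested with the word problem. A periodic $\varphi$ is conjugate to one of finitely many classes, so it moves some marking $\nu$ a bounded distance. Let $F$ be the $\varphi$-orbit of $\mu$. Then $\rho_F$ coarsely commutes with $\varphi$, so $\rho_F\nu$ is also moved a bounded distance. Searching the hull, we conjugate $\varphi$ into a fixed finite set, and likewise $\psi$. The centralizers of the elements of this set are finitely generated~\cite[\S6.1]{BD2}, so a table finishes this case.

Let now $\varphi,\psi$ be pseudo-Anosov, and let $e\ge1$ be a constant such that $\varphi^e,\psi^e$ are pure. Set $F_\varphi=\{\varphi^{-N}\mu,\varphi^N\mu\}$ for a large constant $N$, and define $F_\psi$ similarly. Let $o_\varphi,o_\psi$ be closest points to $\pi_S\mu$ on quasi-axes of $\varphi,\psi$ in the curve graph of $S$. The marking $z=\rho_{F_\varphi}\mu$ projects close to $o_\varphi$.

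Suppose $h\varphi=\psi h$, and let $\tau$ be the common translation length. After multiplying $h$ by a power of $\psi^e$, we may assume that $p=\pi_S(hz)$ is within $e\tau+O(1)$ of $o_\psi$. The geodesics joining the two points of $hF_\varphi$, and those joining the two points of $F_\psi$, then follow the quasi-axis of $\psi$ for a distance at least $(N-e)\tau-O(1)$ on both sides of $p$.

We claim that $hz\in H_{K'}(F_\psi)$ for a constant $K'$. The condition for $Y=S$ is clear. Let $Y$ be proper, and choose a large constant $R$ before choosing $N$.
\begin{itemize}
\item If $\partial Y$ is farther than $R$ from $p$, then it is far from one of the two geodesics from $p$ to $\pi_SF_\psi$. By bounded geodesic image, $\pi_Y(hz)$ is close to a point of $\pi_YF_\psi$.
\item Otherwise, $\partial Y$ is far from the geodesic joining $h\varphi^{N}\mu$ to $\psi^{N}\mu$, and likewise for $-N$. Then $\pi_Y(hF_\varphi)$ is close to $\pi_YF_\psi$, and we use $hz\in H_K(hF_\varphi)$.
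\end{itemize}

So every conjugator, up to a power of $\psi^e$, takes a point of $H_K(F_\varphi)$ to a point of $H_{K'}(F_\psi)$. By Lemma~\ref{lem:hull} we can list polynomially many candidates, and test them. When $\psi=\varphi$, the successful candidates and $\varphi^e$ generate the centralizer.\qed

\section{Thurston equivalence in polynomial time}
\begin{thm}\label{thm:poly}
If $f$ is a topological polynomial or a homeomorphism, then the conjugacy and centralizer problems in $M(f)$ are solvable in polynomial time.
\end{thm}
\begin{proof}
We attach to $g\in M(f)$ an invariant multicurve $\CC(g)$. If $g$ is a homeomorphism, it is the canonical reduction system. Otherwise, start with the canonical Levy multicurve. In each periodic disk, add the canonical reduction system of the return map. In each other disk, add the essential preimages of the curves in its image. Then $\CC(hgh^{-1})=h\CC(g)$, and every return map is periodic, pseudo-Anosov or a Levy-free topological polynomial.

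We can make $\CC(g)$ standard by a conjugation computed in polynomial time. Corollary~\ref{cor:canonical} does this for the Levy multicurve, and Proposition~\ref{prop:homeo}(1) gives a suitable $h_v\in\Mod(S_v)$ for each periodic disk. For another disk $v$, write $h_{g(v)}g_v=xm$. Then $m$ takes the multicurve in $S_v$ to the $x$-preimage of a standard one, which belongs to a finite set; this gives $h_v$. Now lift $(h_v)_v$ as in~\S\ref{ss:decomp}.

Do this for both inputs $g,g'$. They are not conjugate unless they have the same standard multicurve $\CC$ and the same dynamics on its small spheres. In that case every conjugator, and all of $Z(g)$, stabilizes $\CC$.

The conjugators between periodic or pseudo-Anosov return maps are given by Proposition~\ref{prop:homeo}(2). Those between Levy-free return maps are given by Algorithm~\ref{algo:levy}, the table for $\FF$, and Lemma~\ref{lem:rigid}. Algorithm~\ref{algo:assemble} completes the solution.
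\end{proof}

\section{A Latt\`es map with a hard conjugacy problem}\label{s:lattes}
Write $S^2=(\R^2/\Z^2)/\{\pm1\}$, with projection $\pi\colon\R^2\to S^2$, and set $P=\pi(\frac12\Z^2)$. An integer matrix of positive determinant induces a self-map of $S^2$, denoted by the same letter. Let $\Gamma$ be the kernel of $\SL_2(\Z)\to\SL_2(\Z/2)$. Then $\Mod(S^2,P)=\Gamma/\{\pm1\}$, see~\cite[\S2.2]{FM}.

Let $f$ be induced by $z\mapsto2z$. It fixes $p_0=\pi(\frac13,0)$, and we mark $A=P\cup\{p_0\}$.

\subsection{General construction}
Partition $S^2\setminus P$ into finitely many cells, each the injective image of a relatively open convex rational polygon of dimension at most $2$. For $y\notin P$, choose a homeomorphism $\phi_y$ that is isotopic to the identity rel $P$ and takes $p_0$ to $y$. Make this choice continuous on each cell.

Let $N>1$ be prime to $6$, and consider a matrix
\begin{equation}\label{eq:eps}
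\varepsilon\in\Gamma,\qquad\varepsilon\equiv\begin{pmatrix}1/2&*\\0&2\end{pmatrix}\pmod N.
\end{equation}
For $u\in(\Z/N)^\times$, the point $p_u=\pi(u/N,0)$ is fixed by $L=2\varepsilon$. Set
\[g_u=\phi_{p_u}^{-1}\,L\,\phi_{p_u}\colon(S^2,A)\to(S^2,A).\]

\begin{lem}\label{lem:short}
The map $g_u$ belongs to $M(f)$. From $N$, $u$ and a word of length $\ell$ for $\varepsilon$, one can compute in polynomial time an expression of length $O(\ell)$ for $g_u$.
\end{lem}
\begin{proof}
Write $\varepsilon=s_\ell\cdots s_1$ in generators of $\Gamma$. Set $y_0=f(p_u)$ and $y_j=s_j(y_{j-1})$, so that $y_\ell=p_u$ and no $y_j$ lies in $P$. Then
\[g_u=(\phi_{y_\ell}^{-1}s_\ell\phi_{y_{\ell-1}})\cdots(\phi_{y_1}^{-1}s_1\phi_{y_0})\,(\phi_{y_0}^{-1}f\phi_{p_u}).\]
Let $s$ be a generator or $f$. The set of $y$ such that $y$ and $s(y)$ lie in prescribed cells is a finite union of convex rational pieces. By continuity, the isotopy class of $\phi_{s(y)}^{-1}s\phi_y$ is constant on each piece. Every factor is therefore read from a finite table, by locating a point of denominator $N$.

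The first $\ell$ factors lie in $\Mod(S^2,A)$. For the last, choose a path from $p_0$ to $p_u$ avoiding $f^{-1}(P)$, and let $\xi$ push $p_0$ along its $f$-image. Lifting the isotopy gives $\xi f=f\wt\xi$, where $\wt\xi$ fixes $P$ and takes $p_0$ to $p_u$. The last factor thus equals $(\phi_{y_0}^{-1}\xi)f(\wt\xi^{-1}\phi_{p_u})$, which lies in $M(f)$.
\end{proof}

Traces in $\Gamma$ are $\equiv2\pmod4$, and $N$ divides $2\tr\varepsilon-5$. This excludes $\tr\varepsilon=\pm2$, so $\varepsilon$ is hyperbolic. Its centralizer in $\Gamma$ is $\pm\langle\eta\rangle$, with $\varepsilon=\pm\eta^m$ for some $m\ge1$.

Since $3$ is invertible modulo $N$, the kernel of $L-1$ on $(\Z/N)^2$ is spanned by $(1,0)$. Hence $\eta$ multiplies $(1,0)$ by a unit $\theta$, with $\theta^m\equiv\pm1/2\pmod N$.

\begin{lem}\label{lem:conjugators}
The images in $\Gamma/\{\pm1\}$ of the conjugators from $g_u$ to $g_v$ are exactly the $\eta^e$ with $v\equiv\pm\theta^eu\pmod N$.
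\end{lem}
\begin{proof}
For such an $e$, the class $\phi_{p_v}^{-1}\eta^e\phi_{p_u}$ is a conjugator.

Conversely, let $h$ be a conjugator and set $H=\phi_{p_v}h\phi_{p_u}^{-1}$. Then $H(p_u)=p_v$, and $HL=LH\kappa$ for some $\kappa$ isotopic to the identity rel $P\cup\{p_u\}$. Lift $H$ to a homeomorphism $\wt H$ of $\R^2$ fixing $0$. We have $\wt H(z+k)=\wt H(z)+Bk$ for $k\in\Z^2$, where $B\in\Gamma$ represents the image of $h$. Lift $\kappa$ to a map $\wt\kappa$ fixing all preimages of $P\cup\{p_u\}$.

The maps $\wt HL$ and $L\wt H\wt\kappa$ cover the same map and fix $0$, so they agree up to sign. Thus $BL=\pm LB$, and the sign is $+$ because $\tr L\ne0$. It follows that $B=\pm\eta^e$ for some $e$.

Take $z=(u/N,0)$ and $k=(L-1)z\in\Z^2$. Then $L\wt H(z)=\wt H(z+k)=\wt H(z)+Bk$, so
\[(L-1)\wt H(z)=(L-1)Bz.\]
The determinant of $L-1$ is $5-2\tr\varepsilon\ne0$. Hence $\wt H(z)=Bz$, which gives $v\equiv\pm\theta^eu$.
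\end{proof}

\subsection{Long conjugators}
\begin{thm}\label{thm:long}
There is $c>0$ such that, for all large $n$, there are conjugate elements of length at most $n$ in $M(f)$ with the following property. Every conjugator has length at least $2^{cn}$, and its matrix in $\Gamma$ has an entry with at least $2^{cn}$ digits.
\end{thm}
\begin{proof}
Take $N=5^k$. By Selberg's theorem, the Cayley graphs of the groups $\SL_2(\Z/q)$, for fixed generators of $\SL_2(\Z)$, are expanders and so have diameter $O(\log q)$, see~\cite[\S4.4]{Lub}. Taking $q=2N$, we find $\varepsilon$ satisfying~\eqref{eq:eps} of length $O(k)$ in $\SL_2(\Z)$, and hence in its finite-index subgroup $\Gamma$.

The group $(\Z/N)^\times/\{\pm1\}$ is cyclic of order $r=2\cdot5^{k-1}$. It is generated by $2$, and hence by $\theta$. Let $v$ represent its element of order $2$. By Lemma~\ref{lem:short}, the maps $g_1$ and $g_v$ have length $O(k)$.

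By Lemma~\ref{lem:conjugators} they are conjugate, and every conjugator has image $\eta^e$ with $e\equiv r/2\pmod r$. In particular $|e|\ge5^{k-1}$. Since $|\tr\eta|\ge6$, we get $|\tr\eta^e|\ge5^{|e|}$. On the other hand, a word of length $\ell$ has a matrix whose entries have $O(\ell)$ digits.
\end{proof}

\begin{rem}
The image of $Z(g_1)$ is $\langle\eta^r\rangle$, so every generating set of $Z(g_1)$ also contains an exponentially long element. This image has index $r$ in the centralizer of the unmarked map $L$. Consequently, the reduction from marked to unmarked geometric maps in~\cite[\S7]{BD2} and~\cite{BD3} cannot return generators in polynomial time when the unmarked torus map is allowed to vary.
\end{rem}

\subsection{Quadratic residues}
\begin{thm}\label{thm:QR}
There is a randomized algorithm, running in expected polynomial time, with the following specification. It receives a product $N_0$ of two distinct safe primes greater than $7$, and $x\in(\Z/N_0)^\times$. It returns two elements of $M(f)$ that are conjugate if and only if $x$ is a square modulo $N_0$.
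\end{thm}
\begin{proof}
Set $N=35N_0$. We first find a short word satisfying~\eqref{eq:eps}, using continued fractions as in Larsen's work~\cite{Lar}.

Set $q=2N$, and let $0<b<q$ be prime to $q$. The Euclidean algorithm gives a matrix $\varepsilon_b\in\SL_2(\Z)$ with first column $(b,q)$, as a word of length $O(s(b))$. Here $s(b)$ is the sum of the partial quotients of $b/q$. Multiplying on the right by $(\begin{smallmatrix}1&1\\0&1\end{smallmatrix})$ if necessary, we have $\varepsilon_b\in\Gamma$.

Yao and Knuth~\cite{YK} proved that $\sum_bs(b)=O(q\log^2q)$. The mean of $s$ over the units modulo $q$ is therefore $O(\log^3q)$. Choose a random unit $b$, and let $b'$ be the unit with $2bb'\equiv1\pmod N$. Both are uniformly distributed. By Markov's inequality, with probability at least $1/2$ both $s(b)$ and $s(b')$ are $O(\log^3q)$. Repeat until this happens, and set $\varepsilon=\varepsilon_b\varepsilon_{b'}$.

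Let $v\equiv x\pmod{N_0}$ and $v\equiv1\pmod{35}$. Return $g_1$ and $g_v$, using Lemma~\ref{lem:short}.

Suppose that $x$ is a square. Write $N_0=(2p_1+1)(2p_2+1)$, with distinct primes $p_1,p_2\ge5$. The element $2^{12}$ has order $p_1p_2$ modulo $N_0$, so it generates the group of squares. It is also $\equiv1\pmod{35}$. Hence $v$ is a power of $2$ modulo $N$, and $g_1,g_v$ are conjugate by Lemma~\ref{lem:conjugators}.

Conversely, suppose $v\equiv\pm\theta^e\pmod N$. Reducing modulo $35$ and raising to the power $m$ gives $2^e\equiv\pm1\pmod{35}$. As $-1$ is not a power of $2$ modulo $7$, this forces $12\mid e$. The group $(\Z/35)^\times$ has exponent $12$, so $\theta^e\equiv1\pmod{35}$, and the sign in $v\equiv\pm\theta^e$ is $+$. Thus $x\equiv\theta^e\pmod{N_0}$ with $e$ even, and $x$ is a square.
\end{proof}

\end{document}
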